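\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\SN}[1]{$#1$-\textsc{Steiner Network}}
\newcommand{\eps}{\varepsilon}

\title{Directed Steiner Network Problems without Planarity:\\ a Complete Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of \textsc{Directed Steiner Network} consists of an $n$-vertex digraph and a pattern of demands on $k$ terminals. The goal is a smallest subgraph that has a path for every demand. For every class $\D$ of patterns closed under transitive equivalence and identifying vertices, Galby, Kisfaludi-Bak, Marx, and Sharma determined how the exponent of $n$ grows with $k$ on \emph{planar} digraphs. We answer the question for \emph{all} digraphs, up to a factor $k^{o(1)}$ in the exponent. Depending on which of finitely many explicit families lie in $\D$, the problem is
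\begin{enumerate}[nosep]
\item fixed-parameter tractable,
\item solvable with exponent $O(k/\sqrt{\log k})$, but not $k^{1-\eps}$,
\item solvable with exponent $k\log^{O(1)}k$, but not $o(k)$, or
\item solvable with exponent $O(k^2)$, but not $k^{2-\eps}$.
\end{enumerate}
The lower bounds assume hypotheses that survive the recent refutation of the Exponential-Time Hypothesis. The classes with a sublinear exponent turn out to be the same on general digraphs as on planar ones. They include \textsc{Strongly Connected Steiner Subgraph}, for which we improve on the $n^{O(k)}$ algorithm of Feldman and Ruhl.

The classification rests on two unconditional combinatorial theorems. First, the structure theorem of Galby et al.\ holds with no topological assumption: if the pattern has no large tough-pair, then every minimal acyclic solution has $O(k)$ branch vertices. This lets us apply the new subexponential algorithms for sparse constraint satisfaction. Second, the number of irredundant demands in a closed class is either at most $k\log^{O(1)}k$ or of order $k^2$.
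\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In \textsc{Directed Steiner Network} (DSN) we are given a digraph $G$ on $n$ vertices, a set $T\subseteq V(G)$ of $k$ terminals, and a digraph $D$ on $T$, called the \emph{pattern}. A \emph{solution} is a subgraph of $G$ with a $u\to v$ path for each edge, or \emph{demand}, $(u,v)$ of $D$. We ask for the least number of edges in a solution. An out-star pattern gives \textsc{Directed Steiner Tree} (DST), and a directed cycle gives \textsc{Strongly Connected Steiner Subgraph} (SCSS). The best known exponents for these three problems are far apart.

\begin{mdframed}[frametitle={Our starting point}]
\begin{enumerate}[nosep]
\item DST is solvable in time $2^{O(k)}\cdot n^{O(1)}$ by the method of Dreyfus and Wagner~\cite{DW}.
\item SCSS is solvable in time $n^{O(k)}$~\cite{FR}.
\item DSN with $d$ demands is solvable in time $n^{O(d)}$, and hence in time $n^{O(k^2)}$~\cite{FR}.
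\end{enumerate}
\end{mdframed}

Reductions of Chitnis et al.~\cite{CFHM} and of Eiben et al.~\cite{EKPS} indicate that the last two exponents are close to optimal. We ask which exponents occur for other kinds of patterns, and which features of a pattern are responsible for them.

\paragraph{Dichotomy for general graphs.}
For a class $\D$ of digraphs, \SN{\D} is DSN restricted to $D\in\D$. Two patterns are \emph{transitively equivalent} if they have the same transitive closure. We call $\D$ \emph{closed} if it is closed under transitive equivalence and under identifying vertices (loops are discarded). Feldmann and Marx~\cite{FM} found five families $\A_1,\dots,\A_5$ that govern fixed-parameter tractability. If a closed class contains none of them, then the problem is solvable in time $2^{O(k)}\cdot n^{O(1)}$, and otherwise it is W[1]-hard. (We use their result in the form of~\cite[Theorem~1.1]{GKMS}.) Their theorem does not distinguish between the W[1]-hard cases.

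\paragraph{Trichotomy for planar graphs.}
Galby, Kisfaludi-Bak, Marx, and Sharma~\cite{GKMS} made this distinction for planar $G$, using a further finite list of families $\C_1,\dots,\C_\kappa$. The planar exponent is $O(\sqrt k)$ if $\D$ contains no $\C_i$. Otherwise a reduction from \textsc{Grid Tiling} matches the $f(k)\cdot n^{O(k)}$ algorithm of~\cite{EKPS}. Their main tool is a structure theorem: if $\D$ contains no $\C_i$, then minimal planar acyclic solutions have $O(k)$ branch vertices. Its proof cuts the plane into regions by Sperner's lemma and finds a grid in one of them.

\paragraph{Hypotheses.}
The running time lower bounds in these papers assume the Exponential-Time Hypothesis (ETH). It was refuted in October 2026 in preprints of OpenAI and of Anthropic; see Gaspers~\cite{Gaspers} for a proof and a generalization. We use two hypotheses that remain open (see~\cite{SHlive} and~\cite[Section~2.2]{Ye}).
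\begin{itemize}[nosep]
\item The \emph{Satisfiability Hypothesis} (SH)~\cite{SH90,SHlive}: there is no $\eps>0$ such that 3SAT can be solved in time $2^{O(N^{1-\eps})}$, where $N$ is the number of variables plus clauses.
\item The \emph{Clique Hypothesis}: $k$-\textsc{Clique} has no $f(k)\cdot n^{o(k)}$ time algorithm.
\end{itemize}

\paragraph{Our result: four levels for general graphs.}
Two questions arise when planarity is dropped.
\begin{enumerate}[nosep]
\item Which classes admit an exponent $o(k)$?
\item Which classes need a quadratic exponent, and is there one with an exponent such as $k^{3/2}$?
\end{enumerate}
We show that the first boundary is exactly the planar one. For the second, four families of bicliques are the only cause of a quadratic exponent, and without them the exponent is nearly linear.

\begin{mdframed}[frametitle={Our main result}]
\begin{theorem}\label{thm:main}
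Let $\D$ be a closed class and let $\eps>0$.
\begin{enumerate}
\item \textbf{FPT:} If $\D$ contains none of $\A_1,\dots,\A_5$, then \SN{\D}
\begin{itemize}[nosep]
\item[(i)] is solvable in time $2^{O(k)}\cdot n^{O(1)}$.
\end{itemize}
\item \textbf{Subexponential:} If $\D$ contains some $\A_i$ and none of $\C_1,\dots,\C_\kappa$, then it
\begin{itemize}[nosep]
\item[(ii)] is solvable in time $2^{O(k\log k)}\cdot n^{O(k/\sqrt{\log k})}$,
\item[(iii)] but not in time $2^{k^{O(1)}}\cdot n^{O(k^{1-\eps})}$, assuming SH.
\end{itemize}
\item \textbf{Nearly linear:} If $\D$ contains some $\C_i$ and none of $\C_1,\dots,\C_4$, then it
\begin{itemize}[nosep]
\item[(iv)] is solvable in time $n^{k\log^{O(1)}k}$,
\item[(v)] but not in time $f(k)\cdot n^{o(k)}$, assuming the Clique Hypothesis.
\end{itemize}
\item \textbf{Quadratic:} If $\D$ contains one of $\C_1,\dots,\C_4$, then it
\begin{itemize}[nosep]
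\item[(vi)] is solvable in time $n^{O(k^2)}$,
\item[(vii)] but not in time $2^{k^{O(1)}}\cdot n^{O(k^{2-\eps})}$, assuming SH.
\end{itemize}
\end{enumerate}
\end{theorem}
\end{mdframed}

The algorithms are deterministic, and the hidden constants depend on $\D$. In the last three cases the upper and lower exponents agree up to a factor $k^{o(1)}$. We do not close this remaining gap. The reduction behind (v) works for every $\C_i$ and produces planar instances, so we obtain the following.

\begin{corollary}
Assume the Clique Hypothesis and let $\D$ be closed. Then \SN{\D} has an $f(k)\cdot n^{o(k)}$ time algorithm on all digraphs if and only if it has one on planar digraphs, if and only if $\D$ contains no $\C_i$.
\end{corollary}

A strongly connected pattern stays strongly connected under identification, so (ii) applies to SCSS.

\begin{corollary}
SCSS is solvable in time $2^{O(k\log k)}\cdot n^{O(k/\sqrt{\log k})}$ on all digraphs.
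\end{corollary}

\paragraph{Hard classes.}
A \emph{pure out-diamond} has two vertices $r_1,r_2$, each with an edge to each of $t$ further vertices. A \emph{flawed} one has an extra vertex with edges to $r_1$ and $r_2$. These two families, their reversals, and the directed cycles are $\A_1,\dots,\A_5$.

A \emph{$t$-hard-biclique-pattern} has disjoint sets $A,B$ of size $t$ and all edges from $A$ to $B$. It may have one extra source with out-neighborhood $A$, and it may have one extra sink with in-neighborhood $B$. The four choices give $\C_1,\dots,\C_4$. A member of one of the remaining families $\C_i$ consists of two matchings, optional directed paths through their ends, and a bounded number of extra vertices. We refer to~\cite{GKMS} for the list, as we use these families only through Theorem~\ref{thm:gkms} below.

\subsection{Overview of our main result}

Statements (ii) and (iv) are the main contributions. The others are known or follow by adapting known reductions.

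\subsubsection*{Statements (i) and (vi)}
These are due to Feldmann and Marx~\cite{FM} and to Feldman and Ruhl~\cite{FR}, respectively.

\subsubsection*{Statement (ii)}
A \emph{$t$-tough-pair} consists of two groups of $t$ irredundant demands, such that no two demands of a group lie on a common path of the pattern and no path joins the two groups (Definition~\ref{def:tough}). We use two results of Galby et al.

\begin{theorem}[{\cite[Theorem~1.10 and Section~5.3]{GKMS}}]\label{thm:gkms}
\leavevmode
\begin{enumerate}[nosep,label=(\alph*)]
\item If a closed class has a member with a $t$-tough-pair for every $t$, then it contains some $\C_i$.
\item For each $i$, \textsc{$k\times k$ Grid Tiling} reduces in polynomial time to \SN{\C_i} on planar digraphs with $O(k)$ terminals.
\end{enumerate}
\end{theorem}

The \emph{total branch degree} of a digraph is $\sum_v\max(d^+(v)+d^-(v)-2,0)$. A solution is \emph{edge-minimal} if no edge can be deleted from it. Our first theorem removes planarity from the structure theorem of~\cite{GKMS}.

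\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $D$ be an acyclic pattern on $k$ vertices with no $t$-tough-pair. Then every acyclic edge-minimal solution for $D$, in any digraph, has total branch degree $O_t(k)$.
\end{theorem}

Without planarity this gives no sublinear bound on treewidth. What it does give is a description of the optimum by $O(k)$ constraints, each on at most four vertices of $G$. Such a system can be solved by the following theorem, which comes from the refutation of ETH.

\begin{theorem}[{Gaspers~\cite[Theorem~27]{Gaspers}}]\label{thm:ring}
Consider variables with finite domains and functions $f_1,\dots,f_q$ into a commutative ring, each depending on some of the variables. The \emph{width} of $f_i$ is the sum of the logarithms of the domain sizes of its variables. If the widths are at most $B$ and sum to $L$, then the sum of $\prod_i f_i$ over all assignments can be computed with $2^{O(L/\sqrt{\log(2+L/B)})}$ operations, in addition to reading the input.
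\end{theorem}

\subsubsection*{Statement (iv)}
In an acyclic pattern, an edge is \emph{minimal} if it is the only path between its ends. Two edges are \emph{unrelated} if no end of one reaches an end of the other. A \emph{$t$-biclique} is a pair of $t$-element sets $A,B$ with a minimal edge from every vertex of $A$ to every vertex of $B$.

\begin{theorem}[Gap Theorem]\label{thm:gap}
Let $t,k\ge2$. An acyclic digraph on $k$ vertices with no $t$ pairwise unrelated edges and no $t$-biclique has $O_t(k\log^{2t+1}k)$ minimal edges.
\end{theorem}

Excluding bicliques alone would save only a factor $k^{O(1/t)}$ over the trivial bound. In Section~\ref{sec:gap} we prove the theorem and show that either excluded structure can be identified to a hard-biclique-pattern. Statement (iv) then follows from the algorithm of Feldman and Ruhl. We also show that the bound cannot be improved to $O_t(k)$.

\subsubsection*{Statements (iii), (v), and (vii)}
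Statement (v) follows from Theorem~\ref{thm:gkms}(b), because $k$-\textsc{Clique} reduces in polynomial time to \textsc{$k\times k$ Grid Tiling}~\cite[Theorem~14.28]{book}. For (iii) and (vii) we adapt reductions from~\cite{GNS,CFHM,FM,EKPS} to SH in Section~\ref{sec:lower}.

\subsection{Details of Statement (ii): the structure theorem without planarity}

\paragraph{From branch vertices to crossings.}
We first show that a pattern with no large tough-pair has $O(k)$ minimal edges. We then divide the edges of the solution into $O(k)$ \emph{tracks}, each serving one demand. The division is chosen so that all but $O(k)$ meetings of two tracks are \emph{crossings}, at which the two demands are unrelated.

\paragraph{Finding a homogeneous array.}
In the plane, many crossings force a grid. In general they do not, since the graph formed by the tracks and their crossings may have large girth. We use Ramsey's theorem instead. It gives a part of this graph in which the relation between the first and last demand of a three-edge path depends on only two signs.

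\paragraph{Finding a tough-pair.}
If these two demands are unrelated for one of the four choices of signs, then we have a tough-pair. Otherwise the pattern contains many additional paths in a regular arrangement. The minimal edges on these paths yield a tough-pair elsewhere in the pattern.

\section{Formal definition of a $t$-tough-pair}\label{sec:prelim}

Let $D$ be acyclic. We write $u\le v$ if $D$ has a $u\to v$ path, possibly of length zero. This is a partial order, and the minimal edges are its cover pairs, written $u\lessdot v$. We write $u\parallel v$ if neither $u\le v$ nor $v\le u$; in particular, $u\ne v$ in this case. An \emph{antichain} is a list of vertices any two of which satisfy $u\parallel v$.

Edges $(u,v)$ and $(u',v')$ are \emph{weakly independent} if $v\not\le u'$ and $v'\not\le u$. They are \emph{strongly independent} if $u\parallel u'$ and $v\parallel v'$. Strongly independent edges are vertex-disjoint and weakly independent. (In the outline above, ``unrelated'' demands are meant in this sense. A path from the tail of one to the head of the other is allowed.)

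\begin{definition}[\cite{GKMS}]\label{def:tough}
A \emph{$t$-tough-pair} consists of $2t$ vertex-disjoint minimal edges, divided into sets $E_1,E_2$ of size $t$. Two edges from the same set must be weakly independent, and two edges from different sets must be strongly independent.
\end{definition}

We call an acyclic pattern \emph{$t$-tame} if it has no $t$-tough-pair. Reversing all edges preserves this property.

\begin{observation}\label{obs:tough}
Minimal edges $(u_1,v_1),\dots,(u_{2t},v_{2t})$ form a $t$-tough-pair if
\begin{enumerate}[nosep,label=(\alph*)]
\item they are pairwise strongly independent, or
\item their tails are distinct, their heads form an antichain, and $u_i\parallel u_j$ whenever $i\le t<j$.
\end{enumerate}
\end{observation}

For (b), note that $v_i\le u_j$ would give $v_i<v_j$. Throughout, a solution contains all terminals and has no other isolated vertices. The symbol $\le$ always refers to the pattern, and never to the solution.

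\section{The structure theorem}\label{sec:structure}

We first derive statement (ii) from Theorem~\ref{thm:structure}. The rest of the section proves that theorem.

\subsection{A subexponential algorithm}

Partition the edges of a solution into \emph{pieces}. The \emph{boundary} of a piece consists of those of its vertices that are terminals or lie in another piece. The partition is \emph{small} if every boundary has at most four vertices. The next lemma is close to the structural results of~\cite{FR,CFHM}. We prove it because we need to control boundaries rather than treewidth.

\begin{lemma}\label{lem:scc}
Let $C$ be edge-minimal subject to the vertices of a $p$-element terminal set $R$ being mutually reachable. Then $C$ has a small partition into $O(p)$ pieces.
\end{lemma}

\begin{proof}
Fix $r\in R$. Take an out-tree $T^+$ and an in-tree $T^-$ in $C$, both rooted at $r$, containing $R$, and with all leaves in $R$. By minimality, $C=T^+\cup T^-$. Cut each tree at $R$ and at its own branching vertices into at most $2p$ \emph{segments}. Distinct segments of a tree have distinct sets of terminals below them. Let $W$ consist of $R$ and the branching vertices of both trees, so $|W|\le3p$.

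The components of $T^+\cap T^-$ are directed paths, possibly single vertices. Call them \emph{overlaps}, and call an overlap \emph{free} if it avoids $W$. A vertex outside a free overlap $O$ is \emph{below} $O$ in one of the trees if the tree path between it and $r$ meets $O$. We claim:
\begin{quote}
$(*)$ A vertex common to both trees is below a free overlap $O$ in $T^+$ if and only if it is below $O$ in $T^-$.
\end{quote}
Let $u$ be the first vertex of $O$ and let $e$ be the edge of $T^+$ entering $u$. Then $e\notin T^-$. Suppose that a common vertex $a$ is below $O$ in $T^-$ but not in $T^+$. Going from $r$ to $a$ in $T^+$ and then to $u$ in $T^-$ avoids $e$. So $e$ can be deleted, a contradiction. The converse follows by reversing all edges.

Applying $(*)$ to the terminals shows that two free overlaps lie on the same segment of $T^+$ exactly when they lie on the same segment of $T^-$. This divides the free overlaps into at most $2p$ groups. In a group, let $O_1$ be the overlap nearest to the root and $O_2$ the farthest. By $(*)$, they are the same in both trees. In each tree take the shortest subpath containing $O_1$ and $O_2$, and make the union of these two paths a piece. By $(*)$, a common vertex lies on one of the paths exactly when it lies on the other. Both paths lie in the interiors of segments. Hence only their four ends can be boundary vertices, and pieces of different groups are disjoint.

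Mark $W$, the ends of all these paths, and the ends of the at most $3p$ overlaps that are not free. An unmarked vertex outside the pieces lies in only one tree or is an inner vertex of an overlap. So it has one incoming and one outgoing edge, and they belong to the same trees. The remaining edges therefore form tree paths between consecutive marked vertices. There are $O(p)$ such paths, and each becomes a piece.
\end{proof}

\begin{lemma}\label{lem:pieces}
Let $\D$ be a closed class in which no pattern has a $t$-tough-pair. Every edge-minimal solution $H$ for a pattern $D\in\D$ on $k$ vertices has a small partition into $O_t(k)$ pieces.
\end{lemma}

\begin{proof}
As in~\cite{GKMS}, contract the strong components of $H$ to get an acyclic multigraph $H'$. Identify the terminals in each component to get $D'\in\D$. Paths of $H$ project to $H'$, and paths of $H'$ lift to $H$. So $H'$ is an edge-minimal solution for $D'$. In particular, $H'$ has no parallel edges and $D'$ is acyclic. By Theorem~\ref{thm:structure}, $H'$ has total branch degree $O_t(k)$.

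Call a component \emph{plain} if it has no terminal, one entering edge, and one leaving edge. By minimality, a plain component is a single vertex. Any other component contains a terminal or has degree at least three in $H'$, so the degrees of these components sum to $O_t(k)$. Thus the edges between components form $O_t(k)$ paths whose inner vertices are plain. Each of these paths is a piece.

For a component $C$ that is not plain, let $R_C$ consist of its terminals and its vertices incident to edges outside $C$. Then $\sum_C|R_C|=O_t(k)$. Moreover, $C$ is edge-minimal subject to $R_C$ being mutually reachable. Partition $C$ by Lemma~\ref{lem:scc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We may assume that $G$ itself is a solution. By Theorem~\ref{thm:gkms}(a) and Lemma~\ref{lem:pieces}, an optimum solution has a small partition into at most $q=O(k)$ pieces.

A \emph{blueprint} consists of a set $S$ made of $T$ and at most $4q$ further symbols, together with at most $q$ digraphs $D_1,D_2,\dots$, each on at most four elements of $S$. We require that $\bigcup_iD_i$ has a path for every demand of $D$. There are $2^{O(k\log k)}$ blueprints. Let $\varphi\colon S\to V(G)$ be a map that fixes $T$. Define $c_i(\varphi)$ as the optimum of DSN in $G$ for the demands $\varphi(D_i)$, or as $|E(G)|+1$ if there is no solution. This value depends on at most four vertices, and its table is computable in polynomial time~\cite{FR}.

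The sum $\sum_ic_i(\varphi)$ is never below the optimum, since solutions for the $\varphi(D_i)$ together form a solution for $D$. It equals the optimum for some blueprint and some $\varphi$: take a small partition of an optimum solution, and let $D_i$ be the reachability relation of the $i$th piece on its boundary.

It remains to minimize the sum for a fixed blueprint. Choose $b=O(k\log n)$ with $2^b>n^{4q}$, and put $f_i=2^{b c_i}$. The $j$th digit of $\sum_\varphi\prod_if_i$ in base $2^b$ is the number of maps of total cost $j$. We compute this integer by Theorem~\ref{thm:ring}, modulo a sufficiently large power of two with polynomially many bits. The widths are at most $4\log n$ and sum to at most $4q\log n$. So the time is $n^{O(k/\sqrt{\log k})}$.
\end{proof}

\subsection{Combs and crowns}

For the rest of Section~\ref{sec:structure}, $D$ is a $t$-tame pattern on $k$ vertices. A sequence of minimal edges $(y_1,z_1),(y_2,z_2),\dots$ is \emph{increasing} if $y_1<y_2<\cdots$ or $z_1<z_2<\cdots$. A \emph{comb} is a set of minimal edges whose tails are distinct and form a chain, and whose heads form an antichain.

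\begin{lemma}\label{lem:comb}
Let $s\ge2t$ and let $N$ be large enough in terms of $s$. Let $z_1,\dots,z_N$ be an antichain. Let $p_1,\dots,p_N$ be vertices with $p_j\le z_i$ for all $i<j$ and $p_j\not\le z_j$ for all $j$. Then there are indices $\beta<\alpha$, a set $L$ of $s$ indices strictly between them, and a comb with $s$ edges such that its heads lie in $\{z_i:i\notin L\}$ and each of its tails $a$ satisfies $p_\alpha\le a<z_\beta$.
\end{lemma}

\begin{proof}
For $2\le i<j$ we have $p_j\ne z_i$, because $p_j\le z_1$. So we can choose $a_{i,j}$ with $p_j\le a_{i,j}\lessdot z_i$. Color each quadruple $2\le i'<i<j<j'$ according to whether $a_{i,j}$ and $a_{i',j'}$ are equal, distinct and comparable, or incomparable. By Ramsey's theorem there is a monochromatic set of $3s$ indices, which we rename $1,\dots,3s$.

The first color is impossible, as it gives $p_3\le a_{2,3}=a_{1,5}=a_{3,4}<z_3$. Consider the edges $(a_{i,3s+1-i},z_i)$ for $1\le i\le s$. With the third color they contradict Observation~\ref{obs:tough}(a). So they form a comb. Its lowest tail is at least $p_\alpha$ for some $\alpha>2s$, and its highest tail is below $z_\beta$ for some $\beta\le s$. Take $L=\{s+1,\dots,2s\}$.
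\end{proof}

\begin{lemma}\label{lem:forbidden}
There is $N=N(t)\ge2t$ such that $D$ contains none of the following.
\begin{enumerate}[nosep,label=(\alph*)]
\item An increasing sequence $(y_1,z_1),\dots,(y_N,z_N)$ and vertices $p_1,\dots,p_N$, with $p_j\le z_i$ for all $i<j$ and $p_j\not\le z_j$ for all $j$.
\item An increasing sequence $(y_1,z_1),\dots,(y_N,z_N)$ and vertices $p_1,\dots,p_N$, with $y_i\le p_j$ for all $i>j$ and $y_j\not\le p_j$ for all $j$.
\item A \emph{crown}: vertices $p_1,\dots,p_N,z_1,\dots,z_N$ with $p_j\le z_i$ exactly when $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each configuration contains the smaller ones of its kind, so we may treat the three separately.

(a) Let $i<j$. If $z_i\le z_j$, then $p_j\le z_j$, which is excluded. So it is the tails that increase. If $z_j\le z_i$, then $y_i<y_j<z_i$, contrary to minimality. Hence the $z_i$ form an antichain. Apply Lemma~\ref{lem:comb} with $s=2t$. Let $a$ be a tail of the resulting comb and let $l\in L$. If $a\le y_l$, then $p_\alpha\le y_l<y_\alpha<z_\alpha$, which is excluded. If $y_l\le a$, then $y_\beta<y_l<z_\beta$, contrary to minimality. So $a\parallel y_l$. By Observation~\ref{obs:tough}(b), $t$ edges of the comb and $t$ edges $(y_l,z_l)$ with $l\in L$ form a $t$-tough-pair.

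(b) Reverse the pattern and the order of the indices, and apply (a).

(c) The $z_i$ form an antichain, since $z_i\le z_j$ with $i\ne j$ would give $p_j\le z_j$. By Lemma~\ref{lem:comb}, a large crown has a large comb with heads among the $z_i$. List its edges in the order of their tails. A crown satisfies the conditions on the $p_j$ in (a) for every ordering of its indices, so we obtain configuration (a).
\end{proof}

\subsection{Homogeneous arrays}

An \emph{array} is a finite set of \emph{cells} with one partition into \emph{rows} and one into \emph{columns}. Each row and each column is linearly ordered. A row and a column need not meet. A \emph{refinement} is obtained by deleting cells and splitting rows and columns into arbitrary subsets, which inherit their orders.

A \emph{corner} is a triple $(q,p,r)$ in which $q\ne p$ is in the row of $p$ and $r\ne p$ is in the column of $p$. Its \emph{signature} is $(\sigma,\tau)\in\{-,+\}^2$, where $\sigma=-$ if $q$ precedes $p$, and $\tau=-$ if $r$ precedes $p$. We say that $q$ is on \emph{side} $\sigma$ of $p$, and $r$ on side $\tau$. A cell is \emph{$N$-central} if there are at least $N$ cells on each side of it, both in its row and in its column.

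\begin{lemma}\label{lem:array}
For all $c,N$ there is $K$ with the following property. Suppose that the number of cells of an array is more than $K$ times the total number of rows and columns. Color the corners, the pairs of cells in a row, and the pairs of cells in a column with $c$ colors. Then there is a refinement in which
\begin{enumerate}[nosep]
\item all pairs in rows have one color, all pairs in columns have one color, and the color of a corner depends only on its signature; and
\item some row has $N$ cells that are $N$-central, and so does some column.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the number of cells. Write $R(b,c)$ for the Ramsey number for a monochromatic $b$-clique with $c$ colors. Put $c'=c(c+1)^4$, $b=64cc'N$, and $a=8R(b,c')$. We take $K=8\max\{a,R(b,a^2c^{2a})\}$.

\emph{Step 1.} Split each column into \emph{blocks} of exactly $a$ cells, discarding fewer than $a$ cells per column.

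\emph{Step 2.} Give each pair of cells $q,p$ in a row, with $q$ first, an extended color. It records the color of the pair and the positions of $q$ and $p$ in their blocks. It also records the colors of all corners $(q,p,r)$ with $r$ in the block of $p$, and of all corners $(p,q,r)$ with $r$ in the block of $q$, listed by the position of $r$. There are at most $a^2c^{2a}$ extended colors. Repeated use of Ramsey's theorem splits each row into monochromatic \emph{row parts} of size $b$, discarding fewer than $K/8$ cells per row.

Now let $p$ be a surviving cell and $r$ another cell of its block. For $q$ in the row part of $p$, the color of $(q,p,r)$ depends only on the side $\sigma$ of $q$. Call it $\chi^\sigma(p,r)$, using a blank value if that side is empty.

\emph{Step 3.} Give each pair of surviving cells $r,p$ in a block, with $r$ first, an extended color. It records the color of the pair and the four values $\chi^\pm(p,r)$, $\chi^\pm(r,p)$. There are at most $c'$ extended colors. Split each block into monochromatic \emph{column parts} of size $b$, discarding fewer than $a/8$ cells per block.

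Each step discards at most $M/8$ cells. The \emph{type} of a remaining cell consists of the original pair color of its row part and the extended color of its column part. Keep the cells of the most frequent type, of which there are at least $M/(2cc')$, and take the parts as rows and columns. The first property now holds.

There are at most $2M/b$ parts. Repeatedly delete the cells of any part that has fewer than $8N$ cells left. This removes at most $16NM/b=M/(4cc')$ cells. So $M'>0$ cells remain, and they lie in at most $M'/(4N)$ nonempty rows and columns. Each row or column makes at most $2N$ cells non-central. Hence at least half of the cells are $N$-central, and averaging gives the second property.
\end{proof}

\subsection{Counting the minimal edges}

\begin{lemma}\label{lem:few}
$D$ has $O_t(k)$ minimal edges.
\end{lemma}

\begin{proof}
Form an array whose cells are the minimal edges. There is one row for each tail and one column for each head, ordered arbitrarily. The heads in a row form an antichain, and so do the tails in a column. Write $u\ll v$ if some vertex lies strictly between $u$ and $v$. Color a corner $((u,v'),(u,v),(u',v))$ red if $u'\ll v'$, and color everything else blue. Suppose that there are more than $2Kk$ cells, where $K$ is given by Lemma~\ref{lem:array} for $c=2$ and $N=2t$. Pass to the refinement.

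We claim that for each $\sigma$ there is $\tau(\sigma)$ such that signature $(\sigma,\tau(\sigma))$ is red. Take central cells $(u_1,v),\dots,(u_{2t},v)$ in a column. In the row of $(u_i,v)$ choose a cell $(u_i,v_i)$ on side $\sigma$, greedily keeping the $v_i$ distinct. By Observation~\ref{obs:tough}(a), $v_j<v_i$ for some $i\ne j$. Then $u_j\ll v_i$, so the corner $((u_i,v_i),(u_i,v),(u_j,v))$ is red. This proves the claim.

Now take central cells $(u,v_1),\dots,(u,v_{2t})$ in a row, in this order. In the column of $(u,v_i)$ choose a cell $(u_i,v_i)$, on side $\tau(+)$ if $i\le t$ and on side $\tau(-)$ if $i>t$. Again keep the $u_i$ distinct. For $i\le t<j$ we get both $u_i\ll v_j$ and $u_j\ll v_i$. So $u_i\le u_j$ would give $u_i\ll v_i$, and $u_j\le u_i$ would give $u_j\ll v_j$. Both contradict minimality. Thus $u_i\parallel u_j$, and Observation~\ref{obs:tough}(b) gives a $t$-tough-pair, a contradiction.
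\end{proof}

\subsection{From branch vertices to crossings}\label{sec:crossings}

Let $H$ be an acyclic edge-minimal solution for $D$, and let $m$ be the number of minimal edges of $D$. For the rest of this section, \emph{demand} means a minimal edge of $D$, and \emph{paths} and \emph{reaches} refer to $H$. Every walk in $H$ is a path. Fix a topological order of $H$. An edge is \emph{after} a vertex $v$ if its tail is $v$ or a later vertex.

An edge is \emph{essential} for a demand $(w,x)$ if it lies on every $w\to x$ path. By minimality, each edge of $H$ is essential for some demand. Concatenating paths gives three facts.
\begin{enumerate}[nosep,label=(F\arabic*)]
\item If $w$ reaches $v$, and $g$ is after $v$ and essential for $(w,x)$, then $g$ lies on every $v\to x$ path.
\item If $e$ enters $v$ and is essential for $(w,x)$, then $w$ does not reach the tail of any other edge entering~$v$.
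\item Suppose that $a$ reaches $b$ and $b$ reaches $c$. An edge on every $a\to c$ path lies on every $a\to b$ path or on every $b\to c$ path.
\end{enumerate}

One demand is \emph{preferred} to another if its head is earlier, or if the heads are equal and its tail is later. The \emph{owner} of an edge is the most preferred demand for which it is essential.

\begin{lemma}\label{lem:heads}
Let $(w,x)$ and $(y,z)$ be distinct demands, and let $v$ lie on all $w\to x$ paths and all $y\to z$ paths. If both demands own an edge after $v$, then $x\parallel z$.
\end{lemma}

\begin{proof}
Otherwise we can name the demands so that $z\le x$ and $(y,z)$ is preferred to $(w,x)$. Let $g$ be an edge after $v$ owned by $(w,x)$. By (F1) and (F3), $g$ lies on every $v\to z$ path or on every $z\to x$ path. In the first case it is essential for $(y,z)$, a contradiction. In the second case $z<x$. By (F3), $g$ is then essential for some demand $(z',x')$ with $z\le z'\lessdot x'\le x$. Here $x'$ is no later than $x$. Also $z'$ is later than $v$, and hence later than $w$. So $(z',x')$ is preferred to $(w,x)$, again a contradiction.
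\end{proof}

For an edge $e$ whose owner has head $x$, let $S(e)$ be the set of all demands with head $x$ for which $e$ is essential. A \emph{track} is a maximal set of edges with the same set $S(e)$. The edges of a track have the same owner, namely the most preferred member of this set. So they lie on a common path, which orders them.

There are at most $2m$ tracks. Indeed, suppose that $(w,x)\in S(e)\cap S(e')$ and that $e$ precedes $e'$. By (F1), $e'$ lies on every path from the head of $e$ to $x$, so $S(e)\subseteq S(e')$. Thus the sets $S(e)$ form a laminar family of nonempty subsets of an $m$-element set.

For each vertex $v$, choose $\lfloor d^-(v)/2\rfloor$ disjoint pairs of edges entering $v$. We call these pairs the \emph{merges} at $v$. By (F2), the tails of the two owners of a merge are incomparable. In particular, its edges lie in different tracks.

\begin{lemma}\label{lem:along}
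Let $\{e_1,f_1\}$ and $\{e_2,f_2\}$ be merges at $v_1$ and $v_2$, where $e_1$ precedes $e_2$ in a track. Let $(y_i,z_i)$ own $f_i$. Then $y_2\not\le y_1$, and the demands $(y_1,z_1)$ and $(y_2,z_2)$ are weakly independent.
\end{lemma}

\begin{proof}
If $y_2\le y_1$, then $y_2$ reaches $v_1$ and hence the tail of $e_2$. This contradicts (F2) for $f_2$. If $z_1\le y_2$, then the tail of the owner of the track reaches $v_1$, $z_1$, $y_2$, and the tail of $f_2$. This contradicts (F2) for $e_2$. Finally, $z_2\not\le y_1$, since $y_1$ is earlier than $v_2$ and $v_2$ reaches $z_2$.
\end{proof}

A merge is \emph{final} if it contains the last edge of a track. Let $\{e,f\}$ be a merge that is not final, let $Q$ be the track of $f$, and let $g$ be the last edge of $Q$. The merge is \emph{stuck to $Q$} if $g$ is essential for the owner of $e$, and this demand owns an edge after the head of $g$.

\begin{lemma}\label{lem:stuck}
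Fewer than $2t$ merges are stuck to any one track.
\end{lemma}

\begin{proof}
List the merges stuck to $Q$ as $\{e_i,f_i\}$ at $v_i$, with the $f_i$ in their order in $Q$. Let $(w_i,x_i)$ own $e_i$, and let $g$ be the last edge of $Q$. Fix $i<j$. Lemma~\ref{lem:along} gives $w_j\not\le w_i$.

Suppose that $w_i\le w_j$. Then there is a $w_i\to x_i$ path through $w_j$, $e_j$, and $g$. It contains $e_i$, and $e_i$ precedes $e_j$ because $v_i$ is earlier than $v_j$. So $v_i$ reaches the tail of $e_j$. The tail of the owner of $Q$ reaches $v_i$, which contradicts (F2) for $f_j$. Hence $w_i\parallel w_j$.

Lemma~\ref{lem:heads}, applied at the head of $g$, gives $x_i\parallel x_j$. The bound follows from Observation~\ref{obs:tough}(a).
\end{proof}

A \emph{crossing} is a merge that is not final and is stuck to neither of its tracks. All but at most $2m+(2t-1)2m=4tm$ merges are crossings.

\begin{lemma}\label{lem:crossing}
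The two owners of a crossing are strongly independent. If two crossings share a track $P$, then the owners of their other edges are vertex-disjoint and weakly independent.
\end{lemma}

\begin{proof}
The first statement follows from (F2) and Lemma~\ref{lem:heads}, as a crossing is not final. For the second, use the notation of Lemma~\ref{lem:along} with $e_1,e_2\in P$. It only remains to exclude $z_1=z_2=z$. Let $Q$ be the track of $f_1$. Its last edge $g$ is after $v_1$. By (F1) and (F3), $g$ lies on every $v_1\to v_2$ path or on every $v_2\to z$ path.

In the first case, $g$ is essential for the owner of $P$. This demand owns an edge after $v_2$, because the second crossing is not final. So the first crossing is stuck to $Q$, a contradiction.

In the second case, $(y_2,z)\in S(g)=S(f_1)$. So $y_2$ reaches $v_1$ and hence the tail of $e_2$. This contradicts (F2) for $f_2$.
\end{proof}

\subsection{Finding a $t$-tough-pair}

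\begin{lemma}\label{lem:fewcrossings}
There are $O_t(m)$ crossings.
\end{lemma}

\begin{proof}
Divide the tracks into \emph{row tracks} and \emph{column tracks} so that at least half of the crossings have one track of each kind. These crossings are the cells of an array. Its rows and columns are given by the tracks and are ordered arbitrarily. Each cell has a \emph{row demand} $(w,x)$ and a \emph{column demand} $(y,z)$, the owners of its two tracks.

Color a pair of cells in a row by the order relations between the tails, and between the heads, of their column demands. Color pairs in a column in the same way, using the row demands. For a corner $(q,p,r)$, let $(y,z)$ be the column demand of $q$ and let $(w,x)$ be the row demand of $r$. Color the corner by the set of those relations that hold among
\[
\mathsf A\colon x\le z,\qquad \mathsf B\colon z\le x,\qquad \mathsf C\colon w\le y,\qquad \mathsf D\colon y\le w .
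\]
If the number of crossings exceeds a large enough multiple of $m$, then Lemma~\ref{lem:array} applies with $N$ from Lemma~\ref{lem:forbidden}. We pass to the refinement and derive a contradiction.

By Lemma~\ref{lem:crossing}, the column demands in a row are vertex-disjoint. By Observation~\ref{obs:tough}(a), they are not pairwise strongly independent in a row of length at least $2t$. So, after reversing all rows if necessary, either their tails increase along every row or their heads do. We say that the rows have \emph{tail type} in the first case and \emph{head type} otherwise. We treat the columns in the same way.

\begin{claim}\label{cl:blocked}
For every signature, at least one of $\mathsf A,\mathsf B,\mathsf C,\mathsf D$ holds.
\end{claim}

\begin{proof}
Suppose that none holds for $(\sigma,\tau)$, and take a central cell. Let $E_1$ consist of the column demands of $t$ cells on side $\sigma$ in its row. Let $E_2$ consist of the row demands of $t$ cells on side $\tau$ in its column. Every edge of $E_1$ is strongly independent of every edge of $E_2$. By Lemma~\ref{lem:crossing}, $(E_1,E_2)$ is a $t$-tough-pair.
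\end{proof}

\begin{claim}\label{cl:rules}
The following hold.
\begin{enumerate}[nosep]
\item No relation holds for two signatures that differ in exactly one sign.
\item $\mathsf A$ fails if $\sigma=-$, and $\mathsf D$ fails if $\sigma=+$. Also, $\mathsf B$ fails if $\tau=-$, and $\mathsf C$ fails if $\tau=+$.
\item For rows of tail type, $\mathsf C$ fails if $\sigma=-$. For rows of head type, $\mathsf B$ fails if $\sigma=+$.
\item For columns of tail type, $\mathsf D$ fails if $\tau=-$. For columns of head type, $\mathsf A$ fails if $\tau=+$.
\end{enumerate}
\end{claim}

\begin{proof}
Exchanging rows and columns swaps $\sigma$ with $\tau$, $\mathsf A$ with $\mathsf B$, and $\mathsf C$ with $\mathsf D$. So it suffices to fix $\tau$ and prove the assertions about $\sigma$.

Take central cells $p_1,\dots,p_N$ in a row, in this order. Their column demands $(y_j,z_j)$ form an increasing sequence. Choose $r_j$ on side $\tau$ in the column of $p_j$, and let $(w_j,x_j)$ be its row demand. The demands $(w_j,x_j)$ and $(y_j,z_j)$ are the owners of the crossing $r_j$, so they are strongly independent. For $i\ne j$, the relations between $(w_j,x_j)$ and $(y_i,z_i)$ are those of the corner $(p_i,p_j,r_j)$. Its signature is $(-,\tau)$ if $i<j$, and $(+,\tau)$ if $i>j$.

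A relation that holds for both values of $\sigma$ therefore gives a crown, contrary to Lemma~\ref{lem:forbidden}(c). If $\mathsf A$ holds for $\sigma=-$, then $x_j\le z_i$ for $i<j$, contrary to Lemma~\ref{lem:forbidden}(a). If $\mathsf D$ holds for $\sigma=+$, then $y_i\le w_j$ for $i>j$, contrary to Lemma~\ref{lem:forbidden}(b). For rows of tail type, $\mathsf C$ with $\sigma=-$ gives $w_2\le y_1<y_2$. For rows of head type, $\mathsf B$ with $\sigma=+$ gives $z_1<z_2\le x_1$. Both contradict strong independence.
\end{proof}

By Claim~\ref{cl:rules}(2), only $\mathsf C$ or $\mathsf D$ can hold for $(-,-)$. Only $\mathsf A$ or $\mathsf B$ can hold for $(+,+)$, and only $\mathsf B$ or $\mathsf D$ for $(-,+)$.

If rows and columns both have tail type, then nothing holds for $(-,-)$. If both have head type, then nothing holds for $(+,+)$. Each case contradicts Claim~\ref{cl:blocked}. By symmetry, we may thus assume that the rows have tail type and the columns have head type. Then $\mathsf D$ holds for $(-,-)$ and $\mathsf B$ holds for $(+,+)$. By Claim~\ref{cl:rules}(1), neither holds for $(-,+)$. This contradicts Claim~\ref{cl:blocked} once more.
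\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
At most $4tm$ merges are not crossings. So by Lemmas~\ref{lem:few} and~\ref{lem:fewcrossings} there are $O_t(k)$ merges. Put $I^\pm=\sum_v\max(d^\pm(v)-1,0)$. Then $I^-$ is at most twice the number of merges. Every sink of $H$ is a terminal, so
\[
I^+\le|E(H)|-|V(H)|+k\le I^-+k .
\]
The total branch degree is at most $I^++I^-=O_t(k)$.
\end{proof}

\section{The gap theorem and cleaning}\label{sec:gap}

This section proves Theorem~\ref{thm:gap} and statement (iv). It is independent of Section~\ref{sec:structure}.

\subsection{Proof of the gap theorem}

Let $D$ satisfy the hypotheses of Theorem~\ref{thm:gap}. A \emph{link} is a pair $(a,b)$ with $a<b$. Links $(a,b)$ and $(a',b')$ are \emph{unrelated} if $a\not\le b'$ and $a'\not\le b$; for edges this agrees with the definition preceding Theorem~\ref{thm:gap}. Replacing a link by an edge on a path between its ends keeps links unrelated. So $D$ has no $t$ pairwise unrelated links.

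\begin{observation}\label{obs:sample}
If $(a,b)$ and $(a',b')$ are drawn independently from the same distribution on links, then $\Pr[a'\le b]\ge1/t^2$.
\end{observation}

Otherwise, by the union bound, $t$ independent samples would be pairwise unrelated with positive probability. Put
\[
\Lambda=\ln(3k^2),\qquad \eta=\frac1{16t^4},\qquad \theta=\frac\eta\Lambda,\qquad h=3\lceil2/\theta\rceil+1,\qquad \delta=\frac\eta h .
\]
Then $1/\delta=O_t(\log k)$. For a nonempty set $F$ of minimal edges, let $n(F)$ be the number of its tails plus the number of its heads, and define
\[
\gamma(F)=\frac{|F|}{n(F)\ln(3|F|)} .
\]
If $F'\subseteq F$ and $|F'|\ge\delta|F|$, then $\gamma(F')\ge\delta\gamma(F)$. Maximizing a density of this kind to obtain expansion is an idea of Koml\'os and Szemer\'edi~\cite{KS}.

A \emph{state} $(F,M,B)$ consists of
\begin{itemize}[nosep]
\item a nonempty set $F$ of minimal edges,
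\item a set $M$ of pairwise unrelated links, each unrelated to every edge of $F$, and
\item a set $B$ of vertices such that $u\lessdot b$ for every tail $u$ of $F$ and every $b\in B$.
\end{itemize}

\begin{lemma}\label{lem:step}
Let $(F,M,B)$ be a state with $\gamma(F)>1/\delta$. Then $|M|,|B|<t$, and there is a state $(F',M',B')$ with $\gamma(F')\ge\delta\gamma(F)$ and $|M'|+|B'|=|M|+|B|+1$.
\end{lemma}

\begin{proof}
Replace $F$ by a nonempty subset that maximizes $\gamma$. Let $\mu$ and $\nu$ be the distributions of the tail and of the head of a uniformly random edge of $F$. A vertex is the tail, or the head, of at most $n(F)<\delta|F|$ edges. So each vertex has mass less than $\delta$ in both distributions. In particular, $F$ has at least $t$ tails, and hence $|B|<t$. We know already that $|M|<t$.

Suppose that some $b\notin B$ has $\mu\{u:u\lessdot b\}\ge\delta$. Then we keep the edges with these tails, add $b$ to $B$, and are done. So assume that
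\begin{equation}\label{eq:nostar}
\mu\{u:u\lessdot b\}<\delta\qquad\text{for all }b\notin B .
\end{equation}

For a vertex $c$ put $\alpha(c)=\mu\{u:u<c\}$ and $\beta(c)=\nu\{v:v>c\}$. Call $c$ a \emph{hub} if $\alpha(c),\beta(c)\ge\eta$. No hub $c$ lies in $B$: some $(u,v)\in F$ has $v>c$, and then $u\not<c$ by minimality.

\begin{claim}\label{cl:chain}
There is a chain $c_1<\dots<c_h$ of hubs.
\end{claim}

\begin{proof}
Call a tail $u$ \emph{light} if some $c(u)>u$ has $\alpha(c(u))<\eta$, and let $\lambda$ be the $\mu$-mass of the light tails. If $\lambda>0$, draw $u$ from $\mu$ conditioned on being light, and apply Observation~\ref{obs:sample} to the link $(u,c(u))$. This gives $(\eta+\delta)/\lambda\ge1/t^2$. So in any case $\lambda\le2t^2\eta=1/(8t^2)$. Call a head $v$ light if some $c<v$ has $\beta(c)<\eta$. In the same way, the light heads have $\nu$-mass at most $1/(8t^2)$.

Draw $u$ from $\mu$ and $v$ from $\nu$ independently. By Observation~\ref{obs:sample}, $\Pr[u\le v]\ge1/t^2$. We have $\Pr[u=v]\le\delta$, and \eqref{eq:nostar} gives $\Pr[u\lessdot v]\le\delta+\nu(B)\le t\delta$. Also $(t+1)\delta\le1/(4t^2)$. So with probability at least $1/(2t^2)$, neither vertex is light and some $c$ satisfies $u<c<v$. Such a $c$ is a hub. Therefore the set $U$ of tails that are not light and lie strictly below a hub has $\mu(U)\ge1/(2t^2)$.

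Suppose that the claim fails. The \emph{rank} of a hub is the largest size of a chain of hubs ending in it, so ranks are less than $h$. For $u\in U$ choose a hub $c(u)>u$ of least rank. There is a set $U'\subseteq U$ with $\mu(U')\ge1/(2t^2h)$ on which this rank is constant.

Let $u,u'\in U'$ satisfy $u'<c(u)$. A vertex strictly between $u'$ and $c(u)$ would be a hub, since $u'$ is not light and $c(u)$ is a hub. Its rank would be smaller than that of $c(u')$, which is impossible. Hence $u'\lessdot c(u)$. For $u,u'$ drawn independently from $\mu$ conditioned on $U'$, \eqref{eq:nostar} now gives
\[
\Pr[u'\le c(u)]\le\frac{2\delta}{\mu(U')}\le4t^2h\delta=\frac1{4t^2} .
\]
This contradicts Observation~\ref{obs:sample}.
\end{proof}

\begin{claim}\label{cl:expand}
Every hub $c$ satisfies $\alpha(c)+\beta(c)\le1-\theta$.
\end{claim}

\begin{proof}
Let $F_1=\{(u,v)\in F:u<c\}$ and $F_2=\{(u,v)\in F:v>c\}$. No minimal edge $(u,v)$ has $u<c<v$. So $F_1$ and $F_2$ have no common tail and no common head, and $n(F_1)+n(F_2)\le n(F)$. Each has at least $\eta|F|$ edges, and thus at most $(1-\eta)|F|$. Since $\gamma(F_i)\le\gamma(F)$,
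\[
|F_1|+|F_2|\le\gamma(F)\,n(F)\ln\bigl(3(1-\eta)|F|\bigr)\le|F|\Bigl(1-\frac{\eta}{\ln(3|F|)}\Bigr)\le(1-\theta)|F| . \qedhere
\]
\end{proof}

The function $\alpha$ is nondecreasing along the chain of Claim~\ref{cl:chain}. By the choice of $h$, some $i$ has $\alpha(c_{i+3})-\alpha(c_i)\le\theta/2$. Consider the link $\ell=(c_{i+1},c_{i+2})$. An edge $(u,v)\in F$ that is not unrelated to $\ell$ satisfies $u<c_{i+3}$ or $v>c_i$. By Claim~\ref{cl:expand}, the fraction of such edges is at most
\[
\alpha(c_{i+3})+\beta(c_i)\le1-\theta/2\le1-\delta .
\]
Let $F'$ consist of the other edges. Both ends of $\ell$ lie above a tail of $F$ and below a head of $F$. Hence $\ell$ is unrelated to every link of $M$, and $(F',M\cup\{\ell\},B)$ is the required state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $F$ be the set of all minimal edges, which we may assume is nonempty. Suppose that $\gamma(F)>\delta^{-2t}$. Starting from $(F,\emptyset,\emptyset)$, apply Lemma~\ref{lem:step} $2t-1$ times. The last state has $\gamma>1/\delta$ and $|M|+|B|=2t-1$, contrary to the same lemma. Hence $|F|\le2k\Lambda\delta^{-2t}=O_t(k\log^{2t+1}k)$.
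\end{proof}

\subsection{Cleaning: identifying to a hard-biclique-pattern}

\begin{lemma}\label{lem:clean}
Let $\D$ be closed. Suppose that for every $t$, some acyclic member of $\D$ has $t$ pairwise unrelated edges or a $t$-biclique. Then $\C_i\subseteq\D$ for some $i\le4$.
\end{lemma}

\begin{proof}
Fix $t$. Take an acyclic member with a $2t$-biclique or with $4t^2$ pairwise unrelated edges. In the second case we may assume that these edges are minimal. Let $X$ be the vertex set of the structure. No vertex outside $X$ lies on a path between two vertices of $X$. Identify the outside vertices that reach $X$ to a vertex $s$, and the other outside vertices to a vertex $r$. Either may be absent. No edge enters $s$ and none leaves $r$.

In the second case, index the edges by $\{1,\dots,2t\}^2$. Identify tails with the same first index, and heads with the same second index. In both cases the pattern now consists of $s$, $r$, and sets $A,B$ of size $2t$. The edges within $A\cup B$ are exactly all edges from $A$ to $B$.

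Choose $A'\subseteq A$ of size $t$ such that $s$ has edges to all or to none of $A'$. Choose $B'\subseteq B$ of size $t$ such that $r$ has edges from all or from none of $B'$. Merge $A\setminus A'$ into $s$ and $B\setminus B'$ into $r$, creating these vertices if they were absent. Now every vertex of $A'\cup\{s\}$ has an edge to every vertex of $B'\cup\{r\}$. If $s$ has no edge to $A'$, identify it with a vertex of $A'$. If $r$ has no edge from $B'$, identify it with a vertex of $B'$. The result is transitively equivalent to a $t$-hard-biclique-pattern.

One of the four types occurs for infinitely many $t$. Its smaller members arise by identifying vertices within each side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
By Lemma~\ref{lem:clean}, there is $t$ such that all acyclic members of $\D$ satisfy the hypotheses of Theorem~\ref{thm:gap}. Given $D\in\D$, contract its strong components to get an acyclic $D'\in\D$. Replace $D$ by a cycle through each nontrivial strong component, together with one edge for each minimal edge of $D'$. This pattern is transitively equivalent to $D$ and has $d=O_t(k\log^{2t+1}k)$ edges. Run the $n^{O(d)}$ algorithm of~\cite{FR}.
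\end{proof}

In contrast to Lemma~\ref{lem:few}, the number of minimal edges need not be linear here.

\begin{proposition}
Some closed class contains none of $\C_1,\dots,\C_4$, but has acyclic members with arbitrarily many minimal edges per vertex.
\end{proposition}

\begin{proof}
Tomon and Zakharov~\cite{TZ} showed that graphs of separation dimension four can have arbitrarily large average degree. Such a graph has four vertex orders $\pi_1,\dots,\pi_4$ such that, for any two disjoint edges, some order puts both ends of one before both ends of the other. Keep a constant fraction of the edges and reverse some orders. We may then assume that the graph is bipartite with sides $U,V$, and that $\pi_j(v)<\pi_j(u)$ for all $j$ and all edges $uv$ with $u\in U$.

Direct the edges from $U$ to $V$. For each $j$ add a directed path $c^j_1\to c^j_2\to\cdots$ on $|U|+|V|$ new vertices. Add the edges $u\to c^j_{\pi_j(u)}$ for $u\in U$, and $c^j_{\pi_j(v)}\to v$ for $v\in V$. The original edges remain minimal, and the number of vertices grows by a factor of five. Let $\D$ be the smallest closed class containing these patterns. Each member of $\D$ is transitively equivalent to an identification of one of them.

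Suppose that an acyclic identification has a $6$-biclique $(A,B)$. The image of each added path meets each of the antichains $A$ and $B$ at most once. So there are distinct $a,a'\in A$ and distinct $b,b'\in B$ that are not images of path vertices. The edges $(a,b)$ and $(a',b')$ come from disjoint original edges $(u,v)$ and $(u',v')$. Up to symmetry, some order has $u$ before $v'$. Then $u$ reaches $v'$ through an added path, so $(a,b')$ is not minimal, a contradiction.
\end{proof}

\section{Hardness proofs and lower bounds}\label{sec:lower}

It remains to prove statements (iii) and (vii).

\subsection{Sparse constraint systems}

A \emph{sparse system} has a bipartite graph with sides $X,Y$ and $m$ edges, in which all degrees are between one and four. Each vertex has a finite domain, and each edge $c=xy$ with $x\in X$ has a set $R_c$ of allowed pairs of values. The system is \emph{satisfiable} if the vertices can be given values so that every edge receives an allowed pair. The next lemma is an instance of Marx's embedding method~\cite{Marx}. The use of Bene\v{s} networks for it is due to Curticapean et al.~\cite{CDNW}.

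\begin{lemma}\label{lem:csp}
Assuming SH, there is no $\eps>0$ such that sparse systems of size $n$ can be decided in time $2^{m^{O(1)}}\cdot n^{O(m^{1-\eps})}$.
\end{lemma}

\begin{proof}
Take a 3SAT formula of size $N$. With a linear increase in size, we may assume that every variable occurs at most three times. Let $q$ be a power of two with $2\le q\le\sqrt N$. The Bene\v{s} network is a bipartite graph of maximum degree at most four with $m=O(q\log q)$ edges, $q$ inputs, and $q$ outputs. Every matching of inputs to outputs can be routed on vertex-disjoint paths in polynomial time~\cite{Leighton}.

Spread the variables evenly over the inputs and the clauses evenly over the outputs. The occurrences form a bipartite multigraph of maximum degree $O(N/q)$. Split it into $O(N/q)$ matchings and route each of them. Every network vertex then lies on the paths of $O(N/q)$ variables. Its domain consists of the assignments to these variables; at an output we keep only those that satisfy its clauses. Adjacent vertices must agree on their common variables. This system is satisfiable exactly when the formula is, and it has size $2^{O(N/q)}$.

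Suppose that an algorithm runs in time $2^{O(m^c)}\cdot n^{O(m^{1-\eps})}$, where $c\ge1$. Choose $q=\Theta(N^{1/(3c)})$. The formula is decided in time $2^{O(\sqrt N+Nq^{-\eps}\log q)}$, which contradicts SH.
\end{proof}

\subsection{Diamonds and cycles}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
By Lemma~\ref{lem:csp}, it suffices to reduce a sparse system in polynomial time to \SN{\A_i} with $O(m)$ terminals, for each $i$. The gadgets follow~\cite{FM} for diamonds and~\cite{GNS,CFHM} for cycles. In both constructions, $G$ has a vertex $(x,a)$ for each $x\in X$ and each value $a$ of $x$, and likewise vertices $(y,b)$ for $y\in Y$. For each edge $c$ it has a terminal $t_c$.

\emph{Diamonds.} Add terminals $r_1,r_2$ and all edges $r_1\to(x,a)$ and $r_2\to(y,b)$. For $c=xy$ and $(a,b)\in R_c$, add a vertex with edges from $(x,a)$ and $(y,b)$ and an edge to $t_c$. Demand paths from $r_1$ and $r_2$ to every $t_c$.

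A solution uses an edge into a value vertex of each element of $X\cup Y$. For each $c$ it uses an edge of each of the three other kinds. So it has at least $|X|+|Y|+3m$ edges. With equality, it selects one value per vertex. The unique edge into $t_c$ then comes from an allowed pair that agrees with both selected values, so the system is satisfiable. Conversely, a satisfying assignment gives a solution of this size. For flawed diamonds, add a terminal with edges to $r_1$ and $r_2$, which every solution must use. For in-diamonds, reverse all edges.

\emph{Cycles.} Add a terminal $r$ and all edges $r\to(x,a)$ and $(y,b)\to r$. For $c=xy$ and $(a,b)\in R_c$, add vertices $g,g'$ and the edges
\[
(x,a)\to g\to g'\to(y,b),\qquad g'\to t_c\to g .
\]
Demand that all terminals be mutually reachable.

A solution uses an edge at $r$ for each element of $X\cup Y$. For each $c$ it uses an edge of each of the five displayed kinds. So it has at least $|X|+|Y|+5m$ edges. With equality, it selects one value per vertex and one edge $g\to g'$ for each $c$. The paths from $r$ to $t_c$ and back must enter at this $g$ and leave at this $g'$. So the selected values form an allowed pair. Conversely, a satisfying assignment gives a solution of this size.
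\end{proof}

\subsection{Hard biclique patterns}

\begin{proof}[Proof of Theorem~\ref{thm:main}(vii)]
We reduce a sparse system to \SN{\C_i}, $i\le4$, with $k=O(\sqrt m)$ terminals. Then $k^{2-\eps}=O(m^{1-\eps/2})$, and Lemma~\ref{lem:csp} applies. We follow Eiben et al.~\cite{EKPS}, adding direct edges to complete the pattern to a biclique.

Color $X$ with $O(1)$ colors so that vertices with a common neighbor get different colors. Split the color classes into $O(\sqrt m)$ classes of size at most $\lceil\sqrt m\rceil$. Say that two vertices of $Y$ conflict if they have neighbors in the same class. Each vertex has $O(\sqrt m)$ conflicts, so $Y$ can be divided into $O(\sqrt m)$ classes without conflicts. Now at most one edge joins any class of $X$ to any class of $Y$. Add empty classes so that each side has $t=O(\sqrt m)$ classes.

The terminals are the classes, and we demand a path from every class $\alpha$ of $X$ to every class $\beta$ of $Y$. The digraph $G$ has the value vertices $(x,a)$ and $(y,b)$, and the following edges:
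\begin{itemize}[nosep]
\item $\alpha\to(x,a)$ for $x\in\alpha$, and $(y,b)\to\beta$ for $y\in\beta$;
\item $(x,a)\to(y,b)$ for every edge $c=xy$ and every $(a,b)\in R_c$;
\item $\alpha\to\beta$ if the system has no edge between $\alpha$ and $\beta$.
\end{itemize}
A solution contains all $t^2-m$ edges of the third kind. If $xy$ is the edge between $\alpha$ and $\beta$, then every $\alpha\to\beta$ path has the form $\alpha\to(x,a)\to(y,b)\to\beta$. So a solution has at least $|X|+|Y|+t^2$ edges. This bound is attained exactly when one value per vertex suffices for all these paths, that is, when the system is satisfiable.

If the pattern has the extra source or sink, add it to $G$ together with its edges. Every solution uses these edges, and they create no new path between the other terminals.
\end{proof}

\end{document}
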